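\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dbarb}{\bar\partial_b}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\nor}{\mathcal N}
\newcommand{\hess}{\mathcal H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newtheorem{maintheorem}{Main Theorem}[section]
\newtheorem{definition}[maintheorem]{Definition}
\newtheorem{lemma}[maintheorem]{Lemma}
\newtheorem{proposition}[maintheorem]{Proposition}

\begin{document}
\title[Failure of global regularity for $\dbar$]{Failure of global regularity for $\dbar$\\ on pseudoconvex domains in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

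A smoothly bounded domain $\Omega$ in a complex manifold is pseudoconvex if the Levi form of its boundary is positive semi-definite. The global regularity problem for such a domain asks whether the equation $\dbar u=f$ has a solution that is smooth on $\overline\Omega$ whenever $f$ is $\dbar$-closed and smooth on $\overline\Omega$. Kohn \cite{Kohn} gave a positive answer in $\C^n$ in 1973, by means of the weights $e^{-t|z|^2}$. We consider the same question in the complex projective space $\PP^n$.

Takeuchi \cite{Takeuchi} proved in 1964 that pseudoconvex domains in $\PP^n$ are Stein, so there is no obstruction in the interior. Ohsawa and Sibony \cite{OS} constructed bounded plurisubharmonic exhaustion functions in 1998. These give estimates in $H^s$ for small $s>0$, by work of Berndtsson and Charpentier \cite{BC} and of Cao, Shaw, and Wang \cite{CSW}. Henkin and Iordan \cite{HI} obtained boundary regularity on the pseudoconcave side. To our knowledge it has remained open whether Kohn's theorem holds in $\PP^n$; see the discussion in \cite{FuShaw}. The same is true of the related question, studied by Sibony \cite{Sibony}, whether there is always a strictly plurisubharmonic function near the boundary. The known negative results concern nonsmooth domains \cite{LS} or other ambient manifolds \cite{ChS}. The latter rely on Levi-flat boundaries, which do not exist in $\PP^n$ for $n\ge3$ by theorems of Lins Neto \cite{LinsNeto} and Siu \cite{Siu}. We show that both questions have a negative answer, even for real-analytic boundaries.

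Both questions are related to the notion of CR plurisubharmonicity due to Nicoara \cite{Nicoara}. She observed that a weight needs a positive Hessian only along the null space of the Levi form, because a large multiple of the Levi form supplies the other directions. She also noted that her regularity theory for $\dbarb$ uses the ambient $\C^N$ only to produce one such weight. Our example has two points of contact with this notion. First, the smooth solvability of one particular $\dbar$ equation on our domain would produce a CR plurisubharmonic function on its boundary. Second, we build the domain itself from weights that are positive only along the future null directions, and we add a large multiple of a transverse form to take care of the rest. These weights are multivalued. They can therefore exist on a compact manifold foliated by complex curves, where the maximum principle rules out a single-valued one.

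\begin{maintheorem}
There is an integer $n_0$ with the following property. For every $n\ge n_0$ there exist a pseudoconvex domain $\Omega\subset\PP^n$ with smooth real-analytic boundary $M$ and a smooth $\dbar$-closed $(0,1)$ form $f$ on a neighborhood of $\overline\Omega$ such that:
\begin{enumerate}
\item[(i)] $M$ contains a compact $9$-dimensional manifold $X$ foliated by complex curves. The Levi form of $M$ is positive definite off $X$ and has exactly one zero eigenvalue on $X$;
\item[(ii)] $M$ carries no strongly CR plurisubharmonic function. In particular, no neighborhood of $M$ carries a smooth strictly plurisubharmonic function;
\item[(iii)] The equation $\dbar u=f$ has no bounded solution on $\Omega$. In particular, it has no solution in $C^\infty(\overline\Omega)$, nor in $H^s(\Omega)$ for $s>n$;
\item[(iv)] The equation $\dbarb u=f|_{T^{0,1}M}$ has no $C^1$ solution on $M$, so the smooth $\dbarb$ cohomology of $M$ is nonzero in degree $(0,1)$.
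\end{enumerate}
\end{maintheorem}

Part (iii) is the failure of Kohn's theorem. Part (i) shows that another basic result does not carry over from $\C^n$, where a compact real-analytic hypersurface contains no complex curve by a theorem of Diederich and Forn\ae ss \cite{DF2}. Part (ii) says that the weight required in \cite{Nicoara} can be absent on a pseudoconvex hypersurface of $\PP^n$, and part (iv) is the boundary version of (iii). The domain is a bundle of small ellipsoids over $X$. It is modelled on the worm domain \cite{DF1}, with the annulus of the worm replaced by a foliated manifold that has no edge. We do not estimate $n_0$. Our method leaves the problem open in low dimensions, in particular in $\PP^2$, and it does not decide solvability in $H^1$.

Section~\ref{defs} fixes the terminology. Section~\ref{psh} introduces the multivalued weights and shows how they give rise to a domain. The manifold $X$ and its weights are constructed in Section~\ref{weights} and placed in projective space in Section~\ref{embedding}. The Main Theorem is proved in Section~\ref{failure}. Sections~\ref{curves} and \ref{details} serve as appendices. They contain two lemmas on covers of curves and a computation postponed from Section~\ref{weights}.

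\section{Definitions and Notation}\label{defs}

A {\it compact curve} is a compact connected Riemann surface. A {\it cover} is a nonconstant holomorphic map of compact curves, and it may be ramified. We denote a bundle and its pullbacks by the same letter, and we write tensor products of line bundles multiplicatively. A holomorphic vector bundle is {\it generated} if finitely many global holomorphic sections span every fiber. $\PP(E)$ is the bundle of lines in $E$. The letters $c$ and $c'$ stand for positive constants that may change from line to line.

\begin{definition}[Nicoara]
Let $M$ be a compact pseudoconvex hypersurface with Levi form $\mathcal L$. A smooth real function $\lambda$ near $M$ is strongly CR plurisubharmonic if its complex Hessian plus $A_0\mathcal L$ is positive definite on $T^{1,0}M$ for some constant $A_0>0$.
\end{definition}

\noindent The definition in \cite{Nicoara} uses a tangential Hessian, which differs from this one by a function times $\mathcal L$. Since $\mathcal L$ vanishes along any complex curve in $M$, such a $\lambda$ is strictly subharmonic on that curve.

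\begin{definition}
A foliated pair $(Z,X)$ consists of a complex manifold $Z$ and a compact connected real submanifold $X$ that is covered by holomorphic charts $(z,\zeta)\in\C\times\C^d$ of $Z$, with $\zeta=x+iy$, in which $X=\{y=0\}$. The leaves of $X$ are the complex curves given locally by $\zeta=\mathrm{const}\in\R^d$.
\end{definition}

\begin{definition}
A real line bundle on $(Z,X)$ is a holomorphic line bundle on $Z$ together with local holomorphic frames, covering $X$, whose transition functions are positive on $X$. These frames are called real.
\end{definition}

\noindent On a leaf the transition functions are holomorphic and real, hence locally constant. Products and inverses of real line bundles are real. The restriction of a real line bundle to $X$ is topologically trivial.

\begin{definition}\label{conformal}
A foliated pair is conformal with scales $L_0,L_1$ if $L_0,L_1$ are real line bundles and $X$ is covered by charts as above, each equipped with a splitting $\zeta=(\zeta_0,\zeta_1)$ and real frames $e_i$ of $L_i$, such that on overlaps
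\begin{equation}\label{scale}
|y_i'|=|y_i|\,|e_i/e_i'|,\qquad y_i=\im\zeta_i,\quad i=0,1.
\end{equation}
\end{definition}

\section{Multivalued CR Plurisubharmonicity}\label{psh}

\begin{definition}
A weight on a real line bundle $L$ is a smooth Hermitian metric on $L|_X$. We represent it by the length $\beta=|e|$ of a real frame $e$. The weight is admissible if $\beta_{z\bar z}<0$ at every point of $X$.
\end{definition}

\noindent The condition does not depend on the frame. The function $\lambda=-\log\beta$ is defined on each leaf up to additive constants, and admissibility means $\lambda_{z\bar z}>|\lambda_z|^2$. Thus $\lambda$ is a multivalued CR plurisubharmonic function whose gradient is self-bounded in the sense of \cite{McNeal}. Nothing is required in the directions transverse to the leaves.

\begin{proposition}\label{domain}
Let $(Z,X)$ be conformal with scales $L_0,L_1$, and let $Z$ be a locally closed complex submanifold of $\PP^n$ with normal bundle $\nor$. Suppose that $N$ and $L_2$ are real line bundles such that:
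\begin{enumerate}
\item[(a)] $NL_i^{-2}$ has an admissible weight $\beta_i$ for $i=0,1,2$;
\item[(b)] $\nor^*\otimes L_2$ has a filtration by holomorphic subbundles whose successive quotients are generated;
\item[(c)] there is a surjective holomorphic bundle map $\nu:\nor\to N$.
\end{enumerate}
Then every neighborhood of $X$ in $\PP^n$ contains the closure of a pseudoconvex domain whose boundary is smooth, real-analytic, and contains $X$. The Levi form is positive definite off $X$ and has exactly one zero eigenvalue on $X$.
\end{proposition}

\pf Extend the charts of Definition~\ref{conformal} to holomorphic charts $(z,\zeta,\eta)$ of $\PP^n$ in which $Z=\{\eta=0\}$. We use finitely many charts, slightly shrunk so that all estimates are uniform, with real frames $e_0,e_1,e_2,e_N$. The weight $\beta_i(z,x)$ is taken in the frame $e_Ne_i^{-2}$.

Let $\mathcal R$ be the real normal bundle of $X$ in $\PP^n$. It has fiber coordinates $\xi=(y,\eta)$, and there is an exact sequence
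$$0\to TZ|_X/TX\to\mathcal R\to\nor|_X\to0.$$
For a $(1,0)$ vector $v=(v_z,v_\zeta,v_\eta)$ at a point of the chart, put
$$\|v\|_1^2=|y|^2|v_z|^2+|v_\zeta|^2,\qquad \|v\|_2^2=|\eta|^2|v_z|^2+|v_\eta|^2,$$
and $\|v\|^2=\|v\|_1^2+\|v\|_2^2$. We write $\hess\psi(v)$ for the complex Hessian of a function $\psi$ applied to $(v,\bar v)$. If $\psi(z,x;\xi)$ is a real quadratic form in $\xi$ with coefficients smooth in $(z,x)$, then $\hess^\circ\psi$ denotes the Hessian computed with $x$ held fixed in the coefficients.

Since $\partial/\partial z$ is tangent to $X$, a smooth function $R_j$ that vanishes to order $j\ge2$ on $X$ satisfies
\begin{equation}\label{error1}
|\hess R_j(v)|\le c'|\xi|^{j-2}\|v\|^2.
\end{equation}
A derivative in $x$ does not lower the order of vanishing either, so
\begin{equation}\label{error2}
|\hess\psi(v)-\hess^\circ\psi(v)|\le c'|\xi|\,\|v\|^2.
\end{equation}

\smallskip\noindent{\bf Step 1:} Let $\psi_1=|y_0|^2/\beta_0+|y_1|^2/\beta_1$. If $Y$ is one component of $y$ and $\beta=\beta(z)>0$, then
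$$\hess\Big(\frac{Y^2}{\beta}\Big)(v)=\frac2\beta\Big|\partial Y(v)-\frac{Y\beta_z}{\beta}v_z\Big|^2-\frac{\beta_{z\bar z}}{\beta^2}\,Y^2|v_z|^2.$$
For an admissible weight the second term controls $Y^2|v_z|^2$, and the first then controls $|\partial Y(v)|^2$. Hence $\hess^\circ\psi_1(v)\ge c\|v\|_1^2$.

\smallskip\noindent{\bf Step 2:} By (b), the bundle $\nor\otimes L_2^{-1}$ has a filtration whose quotients are subbundles of trivial bundles. These quotients carry metrics of semi-negative curvature. We combine them by a standard rescaling, as in \cite{DPS}. A smooth splitting identifies the bundle with the direct sum of the quotients and makes its $\dbar$ operator block triangular. Conjugation by a constant block diagonal matrix makes the off-diagonal blocks as small as we wish in $C^1$ near $X$. This gives metrics $|\cdot|_*$ on $\nor\otimes L_2^{-1}$ whose curvature on $X$ has an arbitrarily small upper bound.

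Since $(\log\beta_2)_{z\bar z}<0$, we can choose $|\cdot|_*$ so that in every chart the metric
$$\psi_2(z,x;\eta)=|\eta\otimes e_2^{-1}|_*^2\,/\beta_2$$
on $\nor$ has negative definite curvature $\Theta$ along the leaves. If $\Gamma\,dz$ is its connection matrix on a leaf, then
$$\hess^\circ\psi_2(v)=|v_\eta+v_z\Gamma\eta|_{\psi_2}^2-\langle\Theta\eta,\eta\rangle_{\psi_2}|v_z|^2\ge c\|v\|_2^2.$$

\smallskip\noindent{\bf Step 3:} Smooth sections of real-analytic vector bundles over $X$ can be approximated in $C^2$ by real-analytic ones \cite{Grauert}. Fix a real-analytic weight $a=|e_N|$ on $N$. By \eqref{scale}, the expressions $a\psi_1$ define a positive definite quadratic form on $TZ|_X/TX$ that does not depend on the chart. Likewise, the expressions $a\psi_2$ define one on $\nor|_X$.

Extend the first form to $\mathcal R$ by means of a smooth projection. In a chart the extension is $a(\psi_1+\psi_3)$, where the quadratic form $\psi_3$ vanishes for $\eta=0$. Therefore $|\hess^\circ\psi_3(v)|\le c'\|v\|\,\|v\|_2$. For a large constant $A_0$, the form $\psi=\psi_1+\psi_3+A_0\psi_2$ satisfies
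\begin{equation}\label{main}
\hess^\circ\psi(v)\ge c\|v\|^2,
\end{equation}
and $q=a\psi$ is a globally defined positive definite form on $\mathcal R$. Inequality \eqref{main} survives a $C^2$-small change of the coefficients, so we may take $q$ real-analytic.

\smallskip\noindent{\bf Step 4:} In a chart we have $\nu(\eta)=w\,e_N$, where $w=\sum\nu_j(z,\zeta)\eta_j$ is holomorphic. The transition functions of $N$ are positive on $X$, so $\ell=a\re w$ is a well-defined linear form on $\mathcal R$. By (c) it is nonzero on every fiber.

Use the Fubini--Study exponential map to identify a neighborhood of the zero section of $\mathcal R$ with a neighborhood of $X$. For small $\varepsilon>0$ set
$$\rho=q-\varepsilon\ell,\qquad\Omega=\{\rho<0\}.$$
Each fiber of $\Omega$ is an open ellipsoid of diameter $O(\varepsilon)$ with the origin on its boundary. Thus $\Omega$ is a domain with smooth real-analytic boundary containing $X$. In a chart, the defining function $\rho/a(z,x)$ has the form
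$$\rho/a=\psi-\varepsilon\re w+R_3+\varepsilon R_2,$$
where $R_j$ vanishes to order $j$ on $X$ and does not depend on $\varepsilon$. The function $\re w$ is pluriharmonic, and $|\xi|=O(\varepsilon)$ on $\overline\Omega$. By \eqref{error1}, \eqref{error2}, and \eqref{main},
$$\hess(\rho/a)(v)\ge(c-c'\varepsilon)\|v\|^2\quad\text{on }\overline\Omega.$$
For small $\varepsilon$ the right-hand side is positive definite off $X$. On $X$ it vanishes only in the direction of the leaf, which is a null direction of the Levi form because the leaf lies in the boundary. \qed

\section{Construction of the Weights}\label{weights}

Let $T$ be an elliptic curve and $B\subset T$ a set of six $3$-torsion points. Let $\pi:C_0\to T$ be a double cover branched exactly over $B$. Then $C_0$ has genus $4$, and its canonical bundle $K$ has degree $6$. We define two foliated pairs over $C_0$.

The first comes from the flat bundle studied by Diederich and Ohsawa \cite{DO}. Write $C_0=\mathbb H/\Gamma_0$, where $\mathbb H$ is the upper half-plane and $\Gamma_0\subset PSL_2(\R)$. With $\Gamma_0$ acting diagonally, let
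$$Z_0=\{(z,\zeta)\in\mathbb H\times\PP^1:\zeta\ne z\}/\Gamma_0,\qquad X_0=(\mathbb H\times\R\PP^1)/\Gamma_0.$$
Let $L_0$ be the tangent bundle along the fibers of $Z_0\to C_0$. The frames $\partial/\partial\zeta$, where $\zeta$ is changed by elements of $PSL_2(\R)$, make $L_0$ real. They satisfy \eqref{scale} because $\im\gamma\zeta=|\gamma'(\zeta)|\im\zeta$. The tensor $dz\,d\zeta/(z-\zeta)^2$ is invariant and has neither zeros nor poles on $Z_0$, so
\begin{equation}\label{LK}
L_0\cong K\quad\text{on }Z_0.
\end{equation}

For the second pair, let $E$ be the complexification of a flat real bundle on $C_0$ with holonomy in $SO_0(7,1)$. Let $Z_1\subset\PP(E)$ be the bundle of null lines, $X_1$ the $S^6$-bundle of real null lines, and $L_1=\OO(1)$. In a parallel frame in which the quadratic form is $u_1^2+\dots+u_7^2-u_8^2$, the null vectors
$$s(\zeta)=(2\zeta,\ 1-\zeta\cdot\zeta,\ 1+\zeta\cdot\zeta),\qquad\zeta\in\C^6,$$
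give a chart in which $X_1=\{\im\zeta=0\}$, together with a frame of $L_1^{-1}$. For real $\zeta$ the vector $s$ is future-pointing, so the dual frames make $L_1$ real. The invariant identity $\langle s,\bar s\rangle=8|\im\zeta|^2$ gives \eqref{scale}.

\begin{lemma}\label{sphere}
The flat bundle can be chosen so that $E$ is semistable and $L_1$ has a weight $h_1$ for which $h_1^5$ is admissible.
\end{lemma}

\noindent The proof is a deformation argument and is given in Section~\ref{details}. We fix such a bundle. It has rank $8$ and trivial determinant.

Given two covers $\varphi_0,\varphi_1:C\to C_0$, put
$$Z(C)=\varphi_0^*Z_0\times_C\varphi_1^*Z_1,\qquad X(C)=\varphi_0^*X_0\times_C\varphi_1^*X_1.$$
This pair is conformal with scales $L_0,L_1$, and $X(C)$ is an $S^1\times S^6$-bundle over $C$. Any cover of $C$ inherits two maps to $C_0$, which we denote by the same letters.

\smallskip\noindent{\bf Note:} The two factors have different roles. By \eqref{LK}, the first provides a real line bundle with many holomorphic sections. Its natural weights, the powers $p^\tau$ of the Poisson kernel, are strictly superharmonic only for $0<\tau<1$, and this interval contains no integer. The second factor supplies admissible weights with integer exponents.

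\begin{proposition}\label{admissible}
For every $\tau_0>0$ there are covers $\varphi_0,\varphi_1:C\to C_0$ with the following property. If $C'\to C$ is any cover and $\tau,\sigma$ are integers with $|\tau|\le\tau_0$ and $1\le\sigma\le5$, then $L_0^\tau L_1^\sigma$ has an admissible weight on $X(C')$.
\end{proposition}

\pf We first make $\varphi_0$ much slower than $\varphi_1$. Correspondences of the following kind appear in \cite{BT}. For a large integer $k\equiv1\pmod3$, let $C$ be the normalization of an irreducible component of
$$\{(p_0,p_1)\in C_0\times C_0:\pi(p_1)=k\,\pi(p_0)\},$$
with its two projections $\varphi_0,\varphi_1$. Fix a flat metric on $T$ with area form $\omega_T$, and let $\delta$ be the distance to $B$. A smooth area form $\mu$ on $C_0$ is comparable to $\pi^*(\omega_T/\delta)$, since $\pi$ is simply ramified over $B$. With $g=\pi\circ\varphi_0$ we get
$$\varphi_0^*\mu\asymp\frac{g^*\omega_T}{\delta(g)},\qquad\varphi_1^*\mu\asymp\frac{k^2\,g^*\omega_T}{\delta(kg)},$$
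with constants independent of $k$. Multiplication by $k$ fixes every point of $B$, so $\delta(kg)\le k\delta(g)$. Hence
\begin{equation}\label{slow}
\varphi_0^*\mu\le\frac{c'}k\,\varphi_1^*\mu.
\end{equation}
This inequality persists on every cover $C'$ of $C$.

Let $h_0$ be any weight on $L_0$ over $X_0$, and put $g_0=h_0^\tau$ and $g_1=h_1^\sigma$. The weight $g_1$ is an increasing concave function of $h_1^5$, so it is admissible. Along the leaves, the forms $\partial\log g_j$ and $\partial\dbar g_j/g_j$ are globally defined on the compact manifold $X_j$. By \eqref{slow} and the Cauchy--Schwarz inequality, $\beta=g_0g_1$ satisfies
\begin{align*}
\frac{i\partial\dbar\beta}{\beta}&=\frac{i\partial\dbar g_1}{g_1}+\frac{i\partial\dbar g_0}{g_0}+2\re\big(i\,\partial\log g_0\wedge\dbar\log g_1\big)\\
&\le\big(-c+c'k^{-1/2}\big)\,\varphi_1^*\mu
\end{align*}
on the leaves of $X(C')$. The constants depend on $\tau_0$ but not on $k$. Fix $k$ so that the coefficient is negative. Then $\beta_{z\bar z}\le0$, with strict inequality except over the finitely many critical points of $\varphi_1:C'\to C_0$.

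Choose a smooth function $\chi$ on $C'$ that equals $|z|^2$ in a coordinate centered at each of these points. Near such a point,
$$\big(\beta(1-\epsilon\chi)\big)_{z\bar z}=(1-\epsilon\chi)\beta_{z\bar z}-\epsilon\,\beta\,(1+O(|z|)).$$
For small $\epsilon>0$ this is negative on a neighborhood that does not depend on $\epsilon$. Outside these neighborhoods the strict inequality is preserved. Thus $\beta(1-\epsilon\chi)$ is admissible. \qed

\section{Embedding Result}\label{embedding}

The goal of this section is the following statement.

\begin{proposition}\label{embed}
There exist covers $\varphi_0,\varphi_1:C\to C_0$, real line bundles $N$ and $L_2$ on $(Z,X)=(Z(C),X(C))$, and an integer $n_0$ such that, for every $n\ge n_0$, some embedding $Z\subset\PP^n$ satisfies the hypotheses of Proposition~\ref{domain}. Moreover, the Fubini--Study class vanishes in $H^2(X,\R)$.
\end{proposition}

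Conditions (a) and (b) of Proposition~\ref{domain} require a normal bundle that is not too positive. We achieve this by passing to covers, using two lemmas that are proved in Section~\ref{curves}.

\begin{lemma}\label{generate}
Let $F$ be a semistable bundle of degree zero and $A$ a line bundle of positive degree on a compact curve. Then $F\otimes A$ is generated on some cover.
\end{lemma}

\begin{lemma}\label{tower}
Let $A$ be a line bundle of positive degree on a compact curve $C$. There are a cover $C'\to C$, an embedding $C'\subset\PP^r$, and an integer $l\ge2$ such that $\OO(l)\cong A$ on $C'$ and the conormal bundle of $C'$ tensored with $A$ is generated.
\end{lemma}

We begin with the first factor, which is embedded once and for all.

\begin{lemma}\label{first}
There are a line bundle $H_0$ of degree $10$ on $C_0$, an embedding $Z_0\subset\PP^{r_0}$ with hyperplane bundle $H_0$, and an integer $b\ge2$ such that the conormal bundle of $Z_0$ tensored with $H_0^b$ is generated.
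\end{lemma}

\pf The function $t=1/(z-\zeta)$ identifies each fiber of $Z_0$ with $\C$. For $\gamma\in\Gamma_0$ we have
$$\gamma'(z)\,t(\gamma z,\gamma\zeta)=t(z,\zeta)+\frac{\gamma''(z)}{2\gamma'(z)}.$$
So $Z_0$ is an affine bundle modelled on $K$, and its fiberwise affine functions form an extension $0\to\OO\to J\to K^{-1}\to0$.

Let $P$ be the pullback of a line bundle of degree $2$ on $T$. It is generated and has degree $4$. The bundle $H_0=KP$ has degree $10$, so it is very ample and $H^1(C_0,H_0)=0$. Every section of $P$ therefore lifts to $J\otimes H_0$. Regard the sections of $J\otimes H_0$ as sections of $H_0$ on $Z_0$. Those that come from $C_0$ embed the base, and on each fiber one of the lifts is a nonconstant affine function. Together they embed $Z_0$ as a smooth locally closed algebraic surface. Choose $b\ge2$ so that the ideal of its closure is generated in degrees at most $b$. \qed

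\medskip\noindent{\bf Proof of Proposition~\ref{embed}:} Set
$$N=L_0^2L_1^5,\qquad L_2=L_0^{2b}L_1^2.$$
Then
$$NL_0^{-2}=L_1^5,\qquad NL_1^{-2}=L_0^2L_1^3,\qquad NL_2^{-2}=L_0^{2-4b}L_1.$$
Take $C$ from Proposition~\ref{admissible} with $\tau_0=4b$. Condition (a) then holds on $C$ and on all its covers, so we may replace $C$ by a cover as often as we like. Below, $K$ and $H_0$ are pulled back by $\varphi_0$, and $E$ by $\varphi_1$. Semistability is preserved by covers \cite[Section 6.4]{Laz}, and so is the property of being generated.

The bundle $G=K^2H_0^{-1}$ has degree $2$ on $C_0$. After passing to a cover, there is a line bundle $A$ of positive degree such that $GA^{-10}$ also has positive degree. By Lemma~\ref{generate} we may assume that $A$, $GA^{-10}$, and $E^*\otimes A$ are generated. Then $G$ is generated as well. As the last cover we take the one from Lemma~\ref{tower}. Now $C\subset\PP^{r_2}$, with hyperplane bundle $H_2$ and $A=H_2^l$.

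Choose an exact sequence
$$0\to S\to\OO^{r_1+1}\to E^*\otimes A\to0$$
on $C$. It embeds $\PP(E)$ in $\PP^{r_1}\times C$, and the hyperplane bundle of $\PP^{r_1}$ restricts to $H_1=L_1A$. The bundle $S\otimes A^8=S\otimes\det S^*$ is an exterior power of $S^*$, so it is generated.

Write $Q=\varphi_1^*Z_1$ and $\Pi=\PP^{r_0}\times\PP^{r_1}\times\PP^{r_2}$. Let $\Pi\subset\PP^{n'}$ be the Segre embedding and $\PP^{n'}\subset\PP^n$ a linear embedding. The hyperplane bundle restricts on $Z$ to $H=H_0H_1H_2$. The inclusion $Z\subset\PP^n$ factors into the following steps.

\smallskip
\begin{center}
\begin{tabular}{ll}
Inclusion & Conormal bundle\\ \hline
$Z\subset Z_0\times Q$ & $K$\\
$Q\subset\PP(E)$ & $L_1^{-2}=H_1^{-2}A^2$\\
$\PP(E)\subset\PP^{r_1}\times C$ & $S\otimes H_1^{-1}$\\
$Z_0\subset\PP^{r_0}$ & generated after tensoring with $H_0^b$\\
$C\subset\PP^{r_2}$ & generated after tensoring with $A$\\
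$\Pi\subset\PP^{n'}$ & generated after tensoring with $H^2$\\
$\PP^{n'}\subset\PP^n$ & a direct sum of copies of $H^{-1}$
\end{tabular}
\end{center}
\smallskip

\noindent The first line holds because $Z$ is the transverse preimage of the diagonal of $C_0\times C_0$. The sixth holds because the Segre variety is cut out by quadrics. The pullbacks of these seven bundles to $Z$ are the quotients of a filtration of $\nor^*$. Since $K,H_0,H_1,H_2$ are generated and $A=H_2^l$, each of the seven is generated after tensoring with $H_0^bH_1^2A^8$. By \eqref{LK},
$$L_2=\big(H_0^bH_1^2A^8\big)\big(G^bA^{-10}\big),$$
and the second factor is generated. This proves (b).

Next, the bundle
$$NH^{-1}=(GA^{-10})\,H_1^4\,H_2^{5l-1}$$
is generated, say by $j$ sections. They define a surjection $H^{\oplus j}\to N$. The normal bundle of $\PP^{n'}$ in $\PP^n$ restricts to $H^{\oplus(n-n')}$ and is a quotient of $\nor$. Hence (c) holds for $n\ge n_0=n'+j$.

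Finally, $L_0$ and $L_1$ are topologically trivial on $X$. By \eqref{LK}, $L_0$ is the pullback of a line bundle of nonzero degree on $C$. So the map $H^2(C,\R)\to H^2(X,\R)$ is zero. Since $H$ is the product of $L_1$ and a line bundle on $C$, its first Chern class vanishes in $H^2(X,\R)$. \qed

\section{Nonexistence Results for the $\dbar$ and $\dbarb$ Operators}\label{failure}

Fix $X\subset Z\subset\PP^n$ as in Proposition~\ref{embed}, and let $U$ be a tubular neighborhood of $X$. On $U$ the Fubini--Study form can be written as $\omega=d\alpha$ with $\alpha$ real. Let $f$ be the $(0,1)$ part of $\alpha$. Comparing types gives
\begin{equation}\label{datum}
\dbar f=0,\qquad\partial f+\overline{\partial f}=\omega.
\end{equation}
The next argument is familiar from the study of Levi-flat hypersurfaces \cite{Siu,CSW}.

\begin{lemma}\label{maximum}
There is no bounded function $u$ on $X$ that is $C^1$ on each leaf and satisfies $\dbar u=f$ on each leaf.
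\end{lemma}

\pf Such a $u$ is smooth on each leaf. By \eqref{datum}, the function $\lambda=2\im u$ satisfies $i\partial\dbar\lambda=\omega$ there. Since $X$ is compact, every $p\in X$ is the center of a coordinate disc of fixed radius in its leaf on which $\lambda_{z\bar z}$ has a fixed positive lower bound. The mean value inequality gives $\lambda(p)\le\sup_X\lambda-c$, with $c>0$ independent of $p$. This is impossible. \qed

\begin{lemma}\label{trace}
Let $\Omega\Subset U$ be a domain with smooth boundary $M$, and let $u$ be a bounded solution of $\dbar u=f$ on $\Omega$. Then there is a bounded function $u^*$ on $M$ that is smooth and satisfies $\dbar u^*=f$ on every smooth complex curve in $M$.
\end{lemma}

\pf Near $p\in M$ write $u=u_0+g$, where $u_0$ is a smooth solution on a full neighborhood of $p$ and $g$ is bounded and holomorphic. For a smooth arc $\gamma$ that enters $\Omega$ transversally at $\gamma(0)=p$, and for large integers $j$, put
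$$m_j(\gamma)=\frac1j\int_j^{2j}u(\gamma(e^{-t}))\,dt.$$

Choose holomorphic coordinates $(z',w)$ centered at $p$ in which $M$ is tangent to $\{\re w=0\}$ and $\re w$ increases into $\Omega$. Then $\gamma(r)=(O(r),\,\tau r+O(r^2))$ with $\re\tau>0$. For small $r$, the domain contains the polydisc centered at $(0,\tau r)$ with radii $c\sqrt r$ in $z'$ and $cr$ in $w$. The Cauchy estimates give
$$g(\gamma(r))=g(0,\tau r)+O(\sqrt r).$$
For each $\vartheta<\pi/2$, the function $t\mapsto g(0,e^{-t})$ is bounded and holomorphic where $|\im t|\le\vartheta$ and $\re t$ is large. By Cauchy's theorem, its integrals over the segments $[j,2j]$ and $[j,2j]-\log\tau$ differ by $O(1)$. It follows that $m_j(\gamma)-m_j(\tilde\gamma)\to0$ for any two such arcs at $p$.

Fix a free ultrafilter on the positive integers and let $u^*(p)$ be the limit of $m_j(\gamma)$ along it. This does not depend on $\gamma$. For $p$ in a small analytic disc in $M$, we may use the arcs $p+rv$ with one constant vector $v$. The corresponding averages of $g$ are holomorphic in $p$ and uniformly bounded, and those of $u_0$ tend to $u_0(p)$. By Montel's theorem, $u^*-u_0$ is holomorphic on the disc. \qed

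\medskip\noindent{\bf Proof of the Main Theorem:} Propositions~\ref{embed} and \ref{domain} give a domain $\Omega\Subset U$ that satisfies (i). A strongly CR plurisubharmonic function would be strictly subharmonic on the leaves, so it could not attain its maximum on $X$. This proves (ii). Lemmas~\ref{trace} and \ref{maximum} exclude a bounded solution of $\dbar u=f$, and the Sobolev embedding theorem gives the rest of (iii). A $C^1$ solution of the $\dbarb$ equation would satisfy $\dbar u=f$ on the leaves, so (iv) follows from Lemma~\ref{maximum}. \qed

\section{Covers of Curves}\label{curves}

Lemma~\ref{generate} is essentially a special case of a theorem of Campana and Flenner \cite{CF}. We include a short proof. Extracting roots of sections on a cover is a device that goes back at least to Bloch and Gieseker \cite{BG}.

\medskip\noindent{\bf Proof of Lemma~\ref{generate}:} A line bundle of positive degree has a power that is generated by two sections. On a suitable cover these sections have roots, which generate the line bundle itself. This settles the case of rank one.

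Let $F$ have rank $d\ge2$ over $C$. On $\PP(F)$, let $\xi$ be the class of $\OO(1)$ and $\phi$ the class of a fiber. Then $\xi^d=0$ and $\xi^{d-1}\phi=1$. By Miyaoka's criterion \cite[Section 6.4]{Laz}, $\xi$ is nef because $F$ is semistable of degree zero. Hence $j\xi+\phi$ is ample for every $j\ge1$. Through any point of $\PP(F)$ there passes a smooth complete intersection curve $Y$ whose class is a multiple of $(j\xi+\phi)^{d-1}$. It covers $C$, and
$$\frac{\xi\cdot Y}{\phi\cdot Y}=\frac{d-1}{j}.$$
For large $j$ the subbundle $\OO(-1)\otimes A\subset F\otimes A$ has positive degree on $Y$, so it is generated on a cover of $Y$.

Thus every vector in a fiber $(F\otimes A)_p$ is the value of a global section at some point over $p$ of some cover. On a Galois cover, the span of the values of global sections is the same at all points over $p$. Taking a Galois cover that dominates the covers for a basis of the fiber, we generate $F\otimes A$ over $p$, hence over all but finitely many points of $C$. Repeat this for each remaining point and pass to a common cover. \qed

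\medskip\noindent{\bf Proof of Lemma~\ref{tower}:} We say that equations {\it cut out} a manifold if it is their common zero set and their differentials span its conormal bundle. Cones are taken without their vertex.

\smallskip\noindent{\bf Step 1:} We may assume that $A$ is very ample. Indeed, by Lemma~\ref{generate} we may assume that $A$ is generated, say by sections $t_j$. Choose a very ample power $A^k$ and a basis $s_i$ of its sections whose zeros are simple and pairwise disjoint. The equations $u_i^k=s_i$, with $u_i\in A$, define a smooth curve over $C$, and the sections $t_j,u_i$ embed it. Replace $C$ by one of its components.

\smallskip\noindent{\bf Step 2:} We reduce to equations with three terms. Embed $C$ by $A$, and choose $D\ge2$ so that forms of degree $D$ cut it out. Take generic linear forms $\ell_1,\dots,\ell_{3m}$ with $m$ large. Their zeros on $C$ are simple and pairwise disjoint. For $e\in\{1,D\}$, any $m$ of the powers $\ell_i^e$ span all forms of degree $e$. Let
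$$R_e=\Big\{(a_i)\in\C^{3m}:\ \sum a_i\ell_i^e=0\text{ on }C\Big\}.$$
The relations in $R_1$ and $R_D$ cut out the cone over $C$ in the space with coordinates $\ell_i$. Moreover, $R_e$ projects onto any $2m$ of the coordinates $a_i$.

For $(a_i)\in R_e$, consider the partial sums
$$y_j=\sum_{i\le j}a_i\ell_i^e=-\sum_{i>j}a_i\ell_i^e,\qquad 2\le j\le 3m-2,$$
as sections over $C$. We claim that for generic $(a_i)$ their zeros are simple, pairwise disjoint, and outside any given finite set. The shorter of the two expressions for $y_j$ has at least two terms, and its coefficients can be prescribed freely. So $y_j$ is a generic member of a linear system without base points, and Bertini's theorem applies. Two indices $j<j'$ divide the relation into three blocks, all of which vanish at a common zero of $y_j$ and $y_{j'}$. The two shortest blocks have at most $2m$ terms together, so their coefficients are independent and generic. One of them has at least two terms, so these two blocks have no common zero. This proves the claim.

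Choose bases of $R_1$ and $R_D$ one generic vector at a time, with all $a_i\ne0$. For each basis vector, introduce its partial sums as new coordinates and replace the relation by
\begin{gather*}
y_2=a_1\ell_1^e+a_2\ell_2^e,\qquad y_j=y_{j-1}+a_j\ell_j^e\quad(3\le j\le3m-2),\\
0=y_{3m-2}+a_{3m-1}\ell_{3m-1}^e+a_{3m}\ell_{3m}^e.
\end{gather*}
These equations cut out the cone. At each of its points at most one coordinate vanishes, and it does so to first order.

\smallskip\noindent{\bf Step 3:} Choose $d>D$ and put $l=d^2$. Introduce one new variable $u$ for each coordinate, substituting $u^l$ for each $\ell_i$ and $u^{le}$ for each partial sum of degree $e$. By the last sentence of Step 2, this substitution is transverse to the cone. The preimage is therefore the cone over a smooth, possibly disconnected, projective curve $C_1$ that is finite over $C$, and $\OO(l)\cong A$ on $C_1$. At most one coordinate vanishes at each point of $C_1$. It is cut out by equations of the form
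\begin{equation}\label{fermat}
u_3^{le}=a\,u_1^{le}+a'u_2^{le},\qquad aa'\ne0,
\end{equation}
where $u_1,u_2,u_3$ stand for three distinct variables.

\smallskip\noindent{\bf Step 4:} We lower the degrees. The right-hand side of \eqref{fermat} is a product of distinct linear factors. Group them into binary forms $G_1,\dots,G_{de}$ of degree $d$. Add variables $t_1,\dots,t_{de}$ and replace \eqref{fermat} by
\begin{equation}\label{low}
t_i^d=G_i(u_1,u_2)\quad(1\le i\le de),\qquad t_1\cdots t_{de}=u_3^{de}.
\end{equation}
These equations imply \eqref{fermat}. At a point of $C_1$ we have $(u_1,u_2)\ne0$, so at most one $G_i$ vanishes. Suppose that $G_i\ne0$ for $i\ge2$. The equations with $i\ge2$ and the product equation then determine all the $t_i$ locally as holomorphic functions of $u$. The remaining equation agrees with \eqref{fermat} up to a nonvanishing factor.

Do this for every equation \eqref{fermat}. The resulting equations cut out a smooth projective curve that is unramified over $C_1$ and has the same hyperplane bundle. Their degrees are at most $dD<l$, so its conormal bundle tensored with $\OO(l)$ is generated. Let $C'$ be one of its components. \qed

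\section{Deformation Computation Details}\label{details}

We deform a flat orthogonal bundle by Kuranishi's method, and then correct the natural weight by solving a Poisson equation, as in homogenization theory \cite{BLP}.

\medskip\noindent{\bf Proof of Lemma~\ref{sphere}:} Fix a conformal metric on $C_0$, with Laplacian $\Delta=\operatorname{tr}\nabla^2$.

\smallskip\noindent{\bf Step 1:} The group $\pi_1(C_0)$ maps onto a free group of rank two, hence onto the alternating group on eight letters. Let $(V,\nabla)$ be the flat Euclidean bundle of rank $7$ associated with the standard representation. This representation is absolutely irreducible. Hence $V$ and $\Lambda^2V$ have no nonzero parallel sections, and the parallel quadratic forms on $V$ are the multiples of $|v|^2$. The Euler characteristic of $C_0$ is negative, so there is a nonzero harmonic $V$-valued $1$-form $\theta$.

Give $V\oplus\R$ the quadratic form $|v|^2-u^2$. Its bundle of infinitesimal isometries is $\mathfrak g=\Lambda^2V\oplus V$, where $v'\in V$ acts by $(v,u)\mapsto(uv',\langle v',v\rangle)$. By Poincar\'e duality, $H^2(C_0,\mathfrak g)=0$. Hodge theory then gives a right inverse $R$ of $d_\nabla$ on $\mathfrak g$-valued $2$-forms. It gains one derivative in H\"older spaces, has coclosed values, and preserves the two summands.

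For small real $t$, the contraction principle solves
$$\mathcal A=t\theta-R(\mathcal A\wedge\mathcal A)$$
in $C^{2,1/2}$ with $\mathcal A=O(t)$. The solution is smooth and coclosed, and $d_\nabla\mathcal A+\mathcal A\wedge\mathcal A=0$. Thus $\nabla+\mathcal A$ is a flat $SO_0(7,1)$ connection. Since $\theta\wedge\theta$ takes values in $\Lambda^2V$, the two components of $\mathcal A$ satisfy
$$\mathcal A^V=t\theta+O(t^3),\qquad\mathcal A^\Lambda=O(t^2)\qquad\text{in }C^2.$$

Let $E$ be the complexification, with the holomorphic structure defined by this connection. The Chern curvature of the fixed Hermitian metric $|v|^2+|u|^2$ is $O(t)$. For small $t$, every holomorphic subbundle of $E$ therefore has degree less than $1$, hence at most $0$. So $E$ is semistable.

\smallskip\noindent{\bf Step 2:} Along a leaf of $X_1$, a real frame of $L_1^{-1}$ is a parallel future-pointing null vector. Write it as $r^{-1}(v,1)$ with $|v|=1$ and $r>0$. This identifies $X_1$ with the unit sphere bundle of $V$, and $r$ is a weight on $L_1$. The equations of parallel transport are
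$$d\log r=\langle\mathcal A^V,v\rangle,\qquad\nabla v=\langle\mathcal A^V,v\rangle v-\mathcal A^V-\mathcal A^\Lambda v.$$
In particular, $d\log r$, $\nabla v$, and $\nabla^2v$ are $O(t)$ along the leaves, uniformly on $X_1$. Since $\mathcal A^V$ is coclosed,
$$\Delta\log r=t^2\big(|\langle\theta,v\rangle|^2-|\theta|^2\big)+O(t^3).$$
It follows that
$$\Delta r^5=5t^2r^5\big(\Phi(v)+O(t)\big),\qquad\Phi(v)=6|\langle\theta,v\rangle|^2-|\theta|^2|v|^2.$$

The field of quadratic forms $\Phi$ has trace $6|\theta|^2-7|\theta|^2=-|\theta|^2$. Its $L^2$ projection onto the parallel quadratic forms is therefore $-c_0|v|^2$ with $c_0>0$. Hence there is a smooth field $W$ of quadratic forms on $V$, independent of $t$, such that
$$\Delta W=-\Phi-c_0|v|^2.$$
Along the leaves we have $d(W(v))=O(1)$ and $\Delta(W(v))=-\Phi(v)-c_0+O(t)$. Therefore
$$\Delta\Big(r^5\big(1+5t^2W(v)\big)\Big)=5t^2r^5\big(-c_0+O(t)\big),$$
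which is negative for small $t\ne0$. The weight $h_1=r\,(1+5t^2W(v))^{1/5}$ has the required property. \qed

\end{document}
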